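\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qn}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Sq}{(S^2\times S^2)}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\CFI}{\widehat{CFI}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

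\begin{document}

\title{One stabilization is not enough for $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two exotic $\R^4$'s which become diffeomorphic after taking connected sums with finitely many copies of $S^2\times S^2$, but not with one copy. The same holds for every open 4-manifold which embeds topologically in a connected sum of copies of $S^2\times S^2$, and in particular for every closed simply-connected spin 4-manifold with one point removed.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Wall \cite{Wal64}, two homeomorphic closed simply-connected smooth 4-manifolds become diffeomorphic after finitely many \emph{stabilizations}, that is, connected sums with $S^2\times S^2$. Gompf \cite{Gom84} extended this to compact orientable 4-manifolds. Whether a single stabilization always suffices is one of the basic questions about exotic smooth structures. For manifolds with boundary, Kang \cite{Kan22} showed that it does not. He used involutive Heegaard Floer homology to find an exotic pair of compact contractible manifolds which survives one stabilization. This work was taken further in \cite{GK24}, and there are counterparts for diffeomorphisms \cite{Lin23} and for knotted surfaces \cite{HKM23}.

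The topology of Kang's manifolds is dictated by the invariant: their boundary is a complicated 3-manifold, chosen for its Floer homology. One would like to see the phenomenon on a manifold given in advance. In this paper we show that it occurs on $\R^4$, and on every closed simply-connected spin 4-manifold once a point is removed.

For open manifolds the question has to be posed with some care. Finitely many stabilizations do not change the end of a manifold, so two smoothings with different ends never become diffeomorphic. The analogue of Wall's question therefore concerns pairs which do become diffeomorphic eventually. Invariants of the end, such as the end Floer homology of \cite{Gad10,EHL26}, cannot tell such a pair apart even before stabilizing.

\begin{thm}\label{thm:main}
There exist smooth manifolds $R_1,R_2$, both homeomorphic to $\R^4$, such that $R_1\sharp k\Sq$ and $R_2\sharp k\Sq$ are diffeomorphic for some $k$, but $R_1\sharp\Sq$ and $R_2\sharp\Sq$ are not diffeomorphic.
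\end{thm}

This is the case $X=\R^4$ of the following more precise statement. An \emph{open} manifold is a connected noncompact manifold without boundary.

\begin{thm}\label{thm:general}
Let $X$ be an open topological 4-manifold which embeds in $\sharp N\Sq$ for some $N$. Then $X$ has two smoothings $X_1,X_2$ such that
\begin{enumerate}
\item $X_1$ and $X_2$ agree outside a compact set;
\item $X_1\sharp k\Sq$ and $X_2\sharp k\Sq$ are diffeomorphic for some $k$;
\item $X_2$ does not embed smoothly in $X_1\sharp\Sq$, with either orientation.
\end{enumerate}
In particular, $X_1\sharp\Sq$ and $X_2\sharp\Sq$ are not diffeomorphic.
\end{thm}

\begin{cor}\label{cor:main}
The conclusion of Theorem \ref{thm:general} holds for the following manifolds:
\begin{itemize}
\item $M\setminus\{\mathrm{pt}\}$, for every closed simply-connected topological 4-manifold $M$ with even intersection form;
\item more generally, the interior of every compact simply-connected spin topological 4-manifold with nonempty connected boundary;
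\item $Y\times\R$, for every closed connected orientable 3-manifold $Y$.
\end{itemize}
\end{cor}

We separate the two smoothings by a compact piece, the trace of a topologically slice link. It lies in $X_2$ and cannot be embedded in $X_1\sharp\Sq$. The main step is to construct compact manifolds $Z_N$ which split off $N$ copies of $S^2\times S^2$ topologically, but whose hat-flavored involutive invariant is still nonzero after one stabilization (Proposition \ref{prop:ZN}). The smoothing $X_1$ is an open subset of $Z_N$. To obtain $Z_N$, we use two surgery exact triangles to turn Kang's computation, which is about contractible manifolds, into a nonvanishing result for a manifold with $b_2^+=1$. We then take boundary sums.

Two of the ideas have a long history. Topologically slice knots are a classical source of exotic $\R^4$'s \cite{Gom85,GS99}, and Manolescu, Marengon and Piccirillo \cite{MMP24} used sliceness to distinguish an exotic pair of closed manifolds. The localization of an exotic pair to an $\R^4$ goes back to Casson \cite{Cas86}; see also \cite{DF92,Gom18}. There a single $\R^4$ is reglued along its end. We need a version in which one of the two sides contains a prescribed compact set.

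Our smoothings of $M\setminus\{\mathrm{pt}\}$ do not extend over the missing point (Remark \ref{rem:end}), so we do not settle Wall's question for closed manifolds. Some recent preprints \cite{Con26,Hom26} draw consequences from a proposed construction of exotic 4-spheres, which would bear on the closed case. Nothing here depends on that proposal. We leave two questions open.

\begin{qn}
Given $n\ge 2$, are there smoothings of $\R^4$ which become diffeomorphic after finitely many stabilizations, but not after $n$?
\end{qn}

\begin{qn}
Does Theorem \ref{thm:main} hold with $\mathbb{CP}^2\sharp\overline{\mathbb{CP}}{}^2$ in place of $S^2\times S^2$?
\end{qn}

Our obstruction answers neither. It vanishes after two stabilizations, and it needs a spin structure.

\subsection*{Organization} Section \ref{sec:prelim} collects the Floer-theoretic results that we use. Section \ref{sec:ansatz} reduces the problem to one about compact manifolds. Section \ref{sec:obstruction} develops an obstruction to embedding knot traces in a stabilized manifold. In Section \ref{sec:proof} we construct the manifolds $Z_N$ and prove the results above.

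\section{Heegaard Floer preliminaries}\label{sec:prelim}

\subsection{Cobordism maps and conjugation}
All Floer groups have coefficients in $\F$. Three-manifolds are closed, connected, oriented and based. Cobordisms are connected and carry a path between the basepoints; when the cobordism is simply-connected, the choice of path is immaterial. We regard a compact connected 4-manifold with connected boundary as a cobordism from $S^3$, by removing a ball. For a knot $J\subset S^3$, we write $X_n(J)$ for the trace of $n$-surgery on $J$, and we denote the unknot by $O$.

A cobordism $W$ from $Y$ to $Y'$ with a $\Spinc$ structure $\fs$ induces a map $\hF_{W,\fs}:\HF(Y)\to\HF(Y')$. We use the following standard properties.

\begin{itemize}
\item[(H1)] \emph{Composition} \cite[Theorem 3.4]{OS06}. The composite $\hF_{W_2,\fs_2}\circ\hF_{W_1,\fs_1}$ is the sum of the maps $\hF_{W_1\cup W_2,\fs}$ over all $\fs$ restricting to $\fs_1$ and $\fs_2$. The sum has a single term if $W_1$ and $W_2$ are glued along a rational homology sphere.
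\item[(H2)] \emph{Conjugation} \cite[Theorem 3.6]{OS06}. There is an involution $\iota$ of $\HF(Y)$, covering the conjugation of $\Spinc$ structures, and $\iota\circ\hF_{W,\fs}=\hF_{W,\bar\fs}\circ\iota$.
\item[(H3)] \emph{Connected sums} \cite{OS04,HMZ18,Zem21}. There is an isomorphism $\HF(Y\sharp Y')\cong\HF(Y)\otimes\HF(Y')$ under which $\iota$ becomes $\iota\otimes\iota$. If $W\natural W'$ is the sum of two cobordisms along their paths, then its map becomes the tensor product of the maps of $W$ and $W'$. (One takes the connected sum of Heegaard diagrams at the basepoints. The polygons counted in the hat theory avoid this region.)
\item[(H4)] \emph{The exact triangle} \cite[Theorem 4.5]{OS05}. For a knot $K\subset S^3$ and an integer $n$, there is an exact sequence
\[
\cdots\to\HF(S^3)\to\HF(S^3_n(K))\xrightarrow{f_n}\HF(S^3_{n+1}(K))\to\HF(S^3)\to\cdots.
\]
The map $f_n$ is induced by attaching a 2-handle along a $(-1)$-framed meridian of $K$, and summing over all $\Spinc$ structures.
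\end{itemize}

\subsection{Large surgeries}
We need two consequences of the large surgery formula of Ozsv\'ath and Szab\'o.

\begin{lem}\label{lem:large}
Let $\ell$ be a null-homologous knot in a rational homology sphere $Y$. Let $W$ be the cobordism obtained by attaching a 2-handle along $\ell$ with framing $-n$, and let $\Sigma\subset W$ be a capped-off Seifert surface. If $n$ is a sufficiently large even integer and $\langle c_1(\fs),[\Sigma]\rangle=0$, then
\[
\hF_{W,\fs}:\HF(Y,\fs|_Y)\to\HF(Y_{-n}(\ell),\fs|_{Y_{-n}(\ell)})
\]
is an isomorphism. For the unknot in $S^3$, this holds for every even $n\ge2$.
\end{lem}
\begin{proof}
Turned around, $W$ is the 2-handle cobordism from $(-Y)_n(\ell)$ to $-Y$. For $n$ large and $|s|\le n/2$, the large surgery formula (\cite[Theorem 2.3]{OS08}, \cite[Theorem 4.1]{OS11}) identifies the map of the $\Spinc$ structure with $\langle c_1,[\Sigma]\rangle+n=2s$ with $\hat v_s:\hat A_s\to\hat B$. Our $\Spinc$ structure has $s=n/2$. Once $s$ is at least as large as the Alexander gradings of all generators, $\hat A_s=\hat B$ and $\hat v_s$ is the identity. The lemma follows by duality \cite[Theorem 3.5]{OS06}. For the unknot, the formula is valid for all $n\ge1$.
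\end{proof}

\begin{lem}\label{lem:tau}
If $\tau(J)\le-2$, then the map $\hF_{X_{-2}(J),\ft}$ of the spin structure $\ft$ is zero.
\end{lem}
\begin{proof}
By \cite[Proposition 3.1]{OS03b}, if $m>\tau(J)$ and $n$ is large, then $\hF_{X_{-n}(J),\fs}=0$ for the $\Spinc$ structure with $\langle c_1(\fs),[\Sigma]\rangle-n=2m$. We apply this with $m=-1$.

Blow up $X_{-2}(J)$ at $n-2$ points. Sliding the 2-handle over the exceptional spheres $e_i$ shows that the blow-up contains $X_{-n}(J)$, whose second homology is generated by $[\Sigma]+\sum e_i$. Extend $\ft$ to a $\Spinc$ structure $\fs$ on the blow-up with $\langle c_1(\fs),e_i\rangle=1$ for all $i$. By the blow-up formula \cite[Theorem 3.7]{OS06}, the map of $\fs$ equals $\hF_{X_{-2}(J),\ft}$. By (H1), it factors through the map of $X_{-n}(J)$ with $\langle c_1,[\Sigma]+\sum e_i\rangle=n-2$, which is zero.
\end{proof}

\subsection{Involutive Heegaard Floer theory}
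Hendricks and Manolescu \cite{HM17} lifted $\iota$ to a chain map. For a self-conjugate $\Spinc$ structure on $Y$, they defined
\[
\CFI(Y)=\CF(Y)\otimes\F[Q]/(Q^2),\qquad \partial_I=\partial+Q(1+\iota).
\]
Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ22} made this construction functorial. A cobordism $W$ with a self-conjugate $\Spinc$ structure and a framed path induces an $\F[Q]/(Q^2)$-linear chain map $\hF^I_W$, which is well defined up to homotopy \cite[Theorem 1.3]{HHSZ22}. We use the following properties from their paper, after setting $U=0$.

\begin{itemize}
\item[(I1)] Modulo $Q$, the map $\hF^I_W$ is the ordinary cobordism map. Changing the framing of the path composes $\hF^I_W$ with a homotopy equivalence.
\item[(I2)] If $W_1$ and $W_2$ are glued along a rational homology sphere, then $\hF^I_{W_1\cup W_2}\simeq\hF^I_{W_2}\circ\hF^I_{W_1}$.
\item[(I3)] The twice-punctured $S^2\times S^2$ induces multiplication by $Q$ on $\CFI(S^3)=\F[Q]/(Q^2)$.
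\end{itemize}

\subsection{Kang's computation}
Let $K_0$ be the $(3,-1)$-cable of $2T_{4,5}\sharp-T_{4,9}$. For the rest of the paper, we put
\[
K=2K_0\sharp-2K_0,\qquad Y_\pm=S^3_{\pm1}(K).
\]
The knot $K$ is slice, so $Y_+$ and $Y_-$ both bound smooth contractible manifolds, obtained by surgery on a slice disk.

\begin{thm}[Kang \cite{Kan22}]\label{thm:kang}
There are smooth contractible manifolds $B_1,B_2$ with boundary $Y_+$ such that
\[
\hF_{B_1}(1)+\hF_{B_2}(1)\notin\im(1+\iota)\subset\HF(Y_+).
\]
\end{thm}

Kang works with $HF^-$, so we explain how to read off this form of his result. By \cite[Lemma 5.1 and the proof of Proposition 4.6]{Kan22}, the knot $K$ has slice disks $D_1,D_2$ whose classes in $\widehat{HFK}(S^3,K)$ satisfy $t_{D_1}+t_{D_2}\notin\im(1+\iota_K)$. Let $B_i$ be the $(+1)$-surgery on $D_i$. The proof of \cite[Proposition 4.4]{Kan22} gives an $\F[U]$-linear chain map $CF^-(Y_+)\to A_0(K)$. It intertwines $\iota$ and $\iota_K$ up to homotopy, and takes the class of $B_i$ to the class of $D_i$. Setting the variables to zero, we get a map $\HF(Y_+)\to\widehat{HFK}(S^3,K)$ which intertwines $\iota$ and $\iota_K$ and sends $\hF_{B_i}(1)$ to $t_{D_i}$. The statement follows.

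\section{An ansatz towards a proof of Theorem \ref{thm:main}}\label{sec:ansatz}

Our plan is to start with two homeomorphic compact manifolds $Z$ and $Z'$. The manifold $Z'$ will contain the trace of a certain link, and $Z\sharp\Sq$ will not. We then want to confine both the trace and the difference between $Z$ and $Z'$ to a copy of $\R^4$. This section shows that this is possible whenever $Z$ has only 2-handles and $Z'$ has enough $S^2\times S^2$ summands. By an \emph{open cell} we mean an open subset homeomorphic to $\R^4$.

\begin{lem}\label{lem:shrink}
Let $M$ be a connected topological 4-manifold without boundary, let $G$ be a compact subset of an open cell in $M$, and let $\Omega\subset M$ be open and nonempty. Then some compactly supported homeomorphism of $M$ takes $G$ into $\Omega$.
\end{lem}
\begin{proof}
Choose a compactly supported homeomorphism $g$ taking the center of the cell into $\Omega$. Shrink $G$ radially, inside the cell, into $g^{-1}(\Omega)$, and then apply $g$.
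\end{proof}

\begin{lem}\label{lem:trace}
Let $L$ be a split union of topologically slice knots, and let $X_0(L)$ be its $0$-trace. For all large $N$, the complement of a ball in $\sharp N\Sq$ contains an open cell in which $X_0(L)$ is smoothly embedded.
\end{lem}
\begin{proof}
The slice disks give a locally flat embedding of $X_0(L)$ in $S^4$ with connected complement. Remove a point from the complement. What remains of it is connected and noncompact, and hence smoothable \cite{Qui82}. This gives a smooth manifold $E$, homeomorphic to $\R^4$, which contains $X_0(L)$ smoothly; compare \cite[Section 9.4]{GS99}.

Let $B\subset E$ be a round ball in topological coordinates, with $X_0(L)\subset\inte B$. Choose a compact connected smooth submanifold $E_0\subset E$ with $B\subset\inte E_0$. The double of $E_0$ is a closed spin manifold of signature zero. Its fundamental group is generated by loops disjoint from $B$. Spin surgery on these loops gives a closed simply-connected spin manifold of signature zero which contains $B$. By \cite{Wal64}, stabilizing it away from $B$ gives $\sharp N\Sq$ for all large $N$. The required cell is $\inte B$.
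\end{proof}

Recall that every Casson handle is homeomorphic to $D^2\times\R^2$ \cite{Fre82}. It therefore has a topological core disk, which is unique up to ambient isotopy. Any two Casson handles have a common refinement. We use Quinn's handle straightening theorem in the following form; see \cite[Section 5]{Gom05} and \cite{Gom17} for expositions.

\begin{thm}[Quinn {\cite[Section 2.2]{Qui82}}]\label{thm:quinn}
Let $f:D^2\times\R^2\to H$ be an orientation-preserving homeomorphism onto a smooth manifold, which is a diffeomorphism near the boundary. Then there is a Casson handle whose every refinement $CH$ embeds smoothly in $H$, with framed attaching circle $f(S^1\times0)$, in such a way that a compactly supported topological isotopy of $H$ rel boundary takes the core of $CH$ to $f(D^2\times0)$.
\end{thm}

\begin{prop}\label{prop:localize}
Let $Z$ be obtained from $B^4$ by attaching 2-handles. Let $h_0:Z\to Z'$ be an orientation-preserving homeomorphism onto a smooth manifold, which is a diffeomorphism near the boundary. Let $G$ be a compact subset of an open cell in $\inte Z'$. Then there are a homeomorphism $h:Z\to Z'$ and a compact connected smooth codimension-zero submanifold $P\subset\inte Z$ such that
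\begin{enumerate}
\item $P$ lies in an open cell in $\inte Z$, and $G\subset h(P)$;
\item $h$ is a diffeomorphism on a neighborhood of $Z\setminus\inte P$;
\item for some $k$, the map $h|_{\partial P}$ extends to a diffeomorphism $P\sharp k\Sq\to h(P)\sharp k\Sq$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:shrink}, we may modify $h_0$ in the interior so that $h_0^{-1}(G)$ lies in the interior of the 0-handle. Let $H_i$ be the $i$-th 2-handle with its attaching region removed. It is open in $Z$, and we identify it with $D^2\times\R^2$ so that $D^2\times0$ is the cocore $c_i$. The open sets $H_i'=h_0(H_i)$ of $Z'$ are disjoint from each other and from $G$.

Apply Theorem \ref{thm:quinn} to the identity of $H_i$ and to $h_0|_{H_i}$, and pass to a common refinement. We get a single Casson handle $CH_i$, with core $\Delta_i$, and smooth embeddings
\[
e_i:CH_i\to H_i,\qquad e_i':CH_i\to H_i'.
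\]
Their framed attaching circles correspond under $h_0$. By the uniqueness of tubular neighborhoods and collars, we may assume that $e_i'=h_0\circ e_i$ near the attaching circle. Put
\[
\Gamma=\partial Z\cup\bigcup_ie_i(\Delta_i),\qquad
\Gamma'=\partial Z'\cup\bigcup_ie_i'(\Delta_i),\qquad
R=Z\setminus\Gamma,\qquad R'=Z'\setminus\Gamma'.
\]
The disks $e_i(\Delta_i)$ and $e_i'(\Delta_i)$ are ambiently isotopic, inside $H_i$ and $H_i'$, to $c_i$ and $h_0(c_i)$ respectively. The complement of the boundary and the cocores in $Z$ is the 0-handle with an open collar added. Hence $R$ and $R'$ are open cells. Moreover $G\subset R'$.

Define a map $\psi$ near $\Gamma$ to be $h_0$ near $\partial Z$, and $e_i'\circ e_i^{-1}$ near $e_i(\Delta_i)$. The two definitions agree near the attaching circles. The map $\psi$ is a local diffeomorphism, and it takes the compact set $\Gamma$ bijectively to $\Gamma'$. It is therefore a diffeomorphism between neighborhoods of $\Gamma$ and $\Gamma'$, and it restricts to a diffeomorphism between neighborhoods of infinity in $R$ and $R'$. By the topological Schoenflies theorem, this restriction agrees outside a compact set with a homeomorphism $R\to R'$; see \cite[Section 2]{Gom18}. Together with $\psi$, this defines a homeomorphism $h:Z\to Z'$ which is a diffeomorphism outside a compact subset of $R$. Now (1) and (2) hold for every sufficiently large $P\subset R$.

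By stable smoothing theory \cite[Theorem 8.6]{FQ90}, (3) holds provided that the Casson--Sullivan class of $h|_P$ vanishes. This class lies in $H^3(P,\partial P;\Z/2)\cong H_1(P;\Z/2)$. Enlarging $P$ replaces it by its image under the inclusion. Since $H_1(R;\Z/2)=0$, it vanishes once $P$ is large enough.
\end{proof}

\section{Obstruction from involutive Heegaard Floer homology}\label{sec:obstruction}

By a \emph{spin filling} we mean a compact simply-connected smooth spin 4-manifold $Z$ whose boundary is a rational homology sphere. It has a unique self-conjugate $\Spinc$ structure $\ft$. By (H2), the class
\[
x_Z=\hF_{Z,\ft}(1)\in\HF(\partial Z,\ft|_{\partial Z})
\]
is fixed by $\iota$.

\begin{defn}
A spin filling $Z$ is \emph{essential} if $x_Z\notin\im(1+\iota)$. Equivalently, there is a linear functional $\lambda$ with $\lambda\circ\iota=\lambda$ and $\lambda(x_Z)=1$.
\end{defn}

We use the hat theory because the connected sum formula then takes place over a field. This gives part (1) of the next lemma.

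\begin{lem}\label{lem:closure}
Let $Z$ and $Z'$ be essential spin fillings.
\begin{enumerate}
\item The boundary sum $Z\natural Z'$ is essential.
\item Let $\ell\subset\partial Z$ be a null-homologous knot. For all large even $n$, attaching a 2-handle along $\ell$ with framing $-n$ gives an essential spin filling.
\item The disk bundle $X_{-2}(O)$ is essential.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we have $x_{Z\natural Z'}=x_Z\otimes x_{Z'}$ by (H3), so we can use the tensor product of the two functionals. In (2), the new manifold is simply-connected, and its intersection form is the sum of that of $Z$ with $\langle-n\rangle$. So it is a spin filling. Its class is the image of $x_Z$ under the isomorphism of Lemma \ref{lem:large}, which commutes with $\iota$ by (H2). The same argument, applied to $B^4$, gives (3).
\end{proof}

The following lemma is the hat-flavored form of \cite[Lemmas 4.1 and 4.2]{Kan22}. Note that for a spin filling, the vanishing of the involutive map up to homotopy involves no choices. Indeed, any two balls and any two paths are isotopic, and the framing is irrelevant by (I1).

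\begin{lem}\label{lem:survive}
If $Z$ is essential, then $\hF^I_{Z\sharp\Sq}$ is not null-homotopic.
\end{lem}
\begin{proof}
By (I1)--(I3), this map sends the cycle $1$ to a cycle homologous to $Q\xi$, where $\xi\in\CF(\partial Z)$ represents $x_Z$. Suppose that
\[
Q\xi=\partial_I(u+Qv)=\partial u+Q\bigl((1+\iota)u+\partial v\bigr).
\]
Then $u$ is a cycle and $x_Z=(1+\iota)[u]$, a contradiction.
\end{proof}

\begin{prop}\label{prop:obstruction}
Let $Z$ be an essential spin filling, and let $J$ be a knot with $\tau(J)\le-2$. Then the interior of $Z\sharp\Sq$ does not contain two disjoint copies of $X_0(J)$, embedded smoothly and preserving orientation.
\end{prop}
\begin{proof}
Suppose that it does. Put $Z^+=Z\natural X_{-2}(O)\natural X_{-2}(O)$, which is essential by Lemma \ref{lem:closure}. The manifold $W=Z^+\sharp\Sq$ contains the two traces and two spheres of square $-2$, all mutually disjoint. These pieces have 2-dimensional spines, so their complement is connected. Join each trace to one of the spheres by an arc, and slide its 2-handle over the sphere. This gives two disjoint copies of $X_{-2}(J)$, and joining these by an arc gives a copy of $X_{-2}(J)\natural X_{-2}(J)$.

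Write $Y=S^3_{-2}(J)$. We have decomposed $W$ into three spin cobordisms
\[
S^3\xrightarrow{\ W_1\ }Y\xrightarrow{\ W_2\ }Y\sharp Y\xrightarrow{\ W_3\ }\partial Z^+,
\]
where $W_1=X_{-2}(J)$ and $W_2=(Y\times I)\natural X_{-2}(J)$. By Lemma \ref{lem:tau} and (H3), the ordinary maps of $W_1$ and $W_2$, in the spin structure, vanish on homology. Since we work over a field, they are null-homotopic.

For $i=1,2$, write $\hF^I_{W_i}=a_i+Qb_i$. By (I1), we have $a_i=\partial H_i+H_i\partial$ for some $H_i$. Adding $\partial_IH_i+H_i\partial_I$ shows that $\hF^I_{W_i}$ is homotopic to a map of the form $Qg_i$. By (I2),
\[
\hF^I_W\simeq\hF^I_{W_3}\circ(Qg_2)\circ(Qg_1)=0,
\]
because $Q^2=0$. This contradicts Lemma \ref{lem:survive} for $Z^+$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to find essential fillings which split off many copies of $S^2\times S^2$ topologically. By Lemma \ref{lem:closure}, the main point is to split off one.

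For a finite-dimensional $\F$-vector space $A$ with an involution $\iota$, let
\[
T(A)=\ker(1+\iota)/\im(1+\iota)
\]
be its Tate cohomology. This is the homology of the differential $1+\iota$. Thus $\dim T(A)\equiv\dim A\pmod2$, and a short exact sequence of spaces with involution gives an exact triangle of the groups $T$. An equivariant map $f$ induces a map $T(f)$.

\begin{lem}\label{lem:rank}
We have $\dim T(\HF(Y_+))\ge3$.
\end{lem}
\begin{proof}
Let $B_1,B_2$ be as in Theorem \ref{thm:kang}, and put $x_i=\hF_{B_i}(1)$. Regard $-B_1$ as a cobordism from $Y_+$ to $S^3$. It induces an $\iota$-invariant functional $\lambda$ on $\HF(Y_+)$. A homology cobordism from $S^3$ to itself induces a degree-preserving isomorphism on $HF^\infty$ \cite[Section 9]{OS03a}, and hence the identity on $\HF(S^3)$. So $\lambda(x_1)=\lambda(x_2)=1$.

The functional $\lambda$ descends to $T(\HF(Y_+))$. It is nonzero on $x_1$, and by Theorem \ref{thm:kang} its kernel contains the nonzero class $x_1+x_2$. The dimension is therefore at least two. It is also odd, since $\HF(Y_+)$ has Euler characteristic one.
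\end{proof}

\begin{prop}\label{prop:V}
There is an essential spin filling $V$, built from handles of index at most two, with intersection form $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, such that $\partial V$ bounds a smooth contractible manifold.
\end{prop}
\begin{proof}
Present $Y_-$ as $(-1)$-surgery on $K$. Let $\mu_1,\mu_2$ be two parallel unlinked meridians of $K$, each with framing $-1$ in this diagram. Let $C$ be the cobordism obtained by attaching 2-handles to $Y_-\times I$ along $\mu_1$ and $\mu_2$. Blowing the meridians down one after the other shows that $C$ is the composite of the two cobordisms
\[
Y_-\longrightarrow S^3_0(K)\longrightarrow Y_+
\]
appearing in (H4). A meridian normally generates $\pi_1(Y_-)$, so $C$ is simply-connected. Linking numbers and framings of meridians, measured in $Y_-$, are larger by one than in the diagram. So the intersection form of $C$ is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Let $\ft$ be the spin structure of $C$.

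We claim that $T(\hF_{C,\ft})\ne0$. The maps $f_{-1}$ and $f_0$ of (H4) commute with $\iota$, by (H2). Since $\HF(S^3)=\F$, each of them is either injective with one-dimensional cokernel, or surjective with one-dimensional kernel. In both cases, the exact triangle of Tate groups shows that the induced map on $T$ has cokernel of dimension at most one. Hence $T(f_0\circ f_{-1})$ has cokernel of dimension at most two. By Lemma \ref{lem:rank}, it is nonzero.

By (H1), we have $f_0\circ f_{-1}=\sum_\fs\hF_{C,\fs}$. The $\Spinc$ structures other than $\ft$ come in conjugate pairs. If $\iota y=y$, then (H2) gives
\[
\hF_{C,\fs}(y)+\hF_{C,\bar\fs}(y)=(1+\iota)\hF_{C,\fs}(y),
\]
so these pairs contribute nothing to $T$. This proves the claim. In other words, there is a class $y\in\HF(Y_-)$ with
\begin{equation}\label{eq:y}
\iota y=y,\qquad\hF_{C,\ft}(y)\notin\im(1+\iota).
\end{equation}

Let $Y_-^\circ$ be $Y_-$ with a small open ball removed. Let $V\subset C$ be the union of $Y_-^\circ\times I$ and the two 2-handles. It has only handles of index at most two, it is simply-connected, and it has the same intersection form as $C$. Its boundary is $-Y_-\sharp Y_+$, which bounds a smooth contractible manifold because $K$ is slice.

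To see that $V$ is essential, push it into the interior of $C$ and join it to $Y_-$ by an arc. This decomposes $C$ along the homology sphere $Y_-\sharp\partial V$, into $(Y_-\times I)\natural V$ followed by some cobordism $C'$. By (H1) and (H3),
\[
\hF_{C,\ft}(y)=\hF_{C',\ft}(y\otimes x_V).
\]
If $x_V=(1+\iota)z$, then $y\otimes x_V=(1+\iota)(y\otimes z)$. By (H2), the right-hand side would then lie in $\im(1+\iota)$, contradicting \eqref{eq:y}.
\end{proof}

\begin{prop}\label{prop:ZN}
For every $N\ge1$, there are an essential spin filling $Z_N$, obtained from $B^4$ by attaching 2-handles, and a smooth manifold $Z_N'$ having $\sharp N\Sq$ as a connected summand, together with an orientation-preserving homeomorphism $Z_N\to Z_N'$ which is a diffeomorphism near the boundary.
\end{prop}
\begin{proof}
Let $V_N$ be the boundary sum of $N$ copies of $V$. It is essential by Lemma \ref{lem:closure}(1), and its boundary is a homology sphere which bounds a smooth contractible manifold $B$. Put $V_N'=B\sharp N\Sq$. The manifolds $V_N$ and $V_N'$ are simply-connected, have the same homology sphere as boundary, and have isomorphic even intersection forms. By \cite{Fre82,Boy86}, the identity of the boundary extends to a homeomorphism $V_N\to V_N'$. We may take it to be smooth on a collar.

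It remains to remove the 1-handles. Draw a Kirby diagram of $V_N$, and let $\ell_1,\dots,\ell_g\subset\partial V_N$ be meridians of the dotted circles. Add clasps between them, away from the disks spanning the dotted circles, until all their pairwise linking numbers in $\partial V_N$ are zero. Each $\ell_i$ still runs once over the $i$-th 1-handle and over no other. Moreover, $\ell_i$ remains null-homologous after any surgery on $\ell_1,\dots,\ell_{i-1}$.

By Lemma \ref{lem:closure}(2), we can attach 2-handles along $\ell_1,\dots,\ell_g$ in turn, with sufficiently negative even framings, so that the result $Z_N$ is an essential spin filling. The new handles cancel all the 1-handles. Let $Z_N'$ be the result of attaching the same handles to $V_N'$, and extend the homeomorphism over them by the identity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:general}]
Let $D$ be the untwisted negative Whitehead double of the left-handed trefoil. It has trivial Alexander polynomial, so it is topologically slice \cite[Theorem 11.7B]{FQ90}, and $\tau(D)=-1$ by \cite{Liv04}. Put $J=D\sharp D$, so that $\tau(J)=-2$. Let $L$ be the split union of two copies of $J$ and two copies of its mirror image. With either orientation, $X_0(L)$ contains two disjoint copies of $X_0(J)$.

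Choose $N$ so large that Lemma \ref{lem:trace} applies to $L$ and that $X$ embeds in $\sharp N\Sq$. Since $X$ is noncompact, its image misses a point, so $X$ embeds topologically in the complement of a ball. Let $Z=Z_N$ and $Z'=Z_N'$ be as in Proposition \ref{prop:ZN}. Then $\inte Z'$ contains an open cell with a smooth copy $G$ of $X_0(L)$ inside it. It also contains a topological copy of $X$, and hence so does $\inte Z$.

Let $h:Z\to Z'$ and $P\subset\inte Z$ be given by Proposition \ref{prop:localize}. Since $P$ lies in an open cell, Lemma \ref{lem:shrink} lets us move the copy of $X$ so that it contains $P$. Call the resulting open subset $X_1\subset\inte Z$, and put $X_2=h(X_1)\subset\inte Z'$. With their induced smooth structures, these are two smoothings of $X$.

They agree outside $P$, by Proposition \ref{prop:localize}(2). They become diffeomorphic after $k$ stabilizations, by Proposition \ref{prop:localize}(3). Finally, $X_2$ contains $G$, and $X_1\sharp\Sq$ is an open subset of $Z\sharp\Sq$. A smooth embedding of $X_2$ in $X_1\sharp\Sq$, with either orientation, would therefore give two disjoint copies of $X_0(J)$ in $Z\sharp\Sq$. This is impossible by Proposition \ref{prop:obstruction}.

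This proves Theorem \ref{thm:general}, and Theorem \ref{thm:main} is the case $X=\R^4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The double of a compact simply-connected spin topological 4-manifold with connected boundary is closed, simply-connected, spin and of signature zero. By \cite{Fre82}, it is homeomorphic to some $\sharp N\Sq$. This covers the first two cases. A closed orientable 3-manifold bounds a 4-manifold obtained from $B^4$ by attaching even-framed 2-handles \cite[Section 5.7]{GS99}. Doubling this manifold gives the third case.
\end{proof}

\begin{rem}\label{rem:end}
For $X=M\setminus\{\mathrm{pt}\}$, with $M$ as in Corollary \ref{cor:main}, the common end of $X_1$ and $X_2$ is never the standard $S^3\times\R$. Suppose it were. Then each $X_i$ would complete to a smoothing $M_i$ of $M$, and $M_1$ would be a connected summand of $Z$. A closed summand with $b_2^+>0$ forces $x_Z=0$ \cite[Lemma 8.2]{OS06}. So $M_1$ would be negative definite and spin, and by Donaldson's theorem $M$ would be $S^4$. Then $M_2$ would be a homotopy sphere containing $X_0(J)$. The nonzero map of $M_2\sharp X_{-2}(O)$ would factor through that of $X_{-2}(J)$, contradicting Lemma \ref{lem:tau}. In particular, both $R_1$ and $R_2$ are exotic.
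\end{rem}

\end{document}
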